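\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\bdn}{bdn}
\def\FC{\mathfrak{C}}
\def\CL{\mathcal{L}}
\def\Zz{\mathbb{Z}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fr{\mathfrak{r}}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

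\title{Burden is sub-additive in every theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that burden (inp-rank) is sub-additive in every first-order theory:
$\bdn(ab/C)\leqslant\bdn(a/C)+\bdn(b/Ca)$. This answers a question of Chernikov and of Ben Yaacov and Chernikov. In this generality only a multiplicative bound was known.

The main step concerns an NTP$_2$ type $P$ in an arbitrary theory. We show that if a global extension of $P$ forks over a model $M$, then this is witnessed by a formula whose parameters outside $M$ realize $P$. Hence, over a suitable model, the burden of $P$ is witnessed by sequences of its own realizations, although $P$ need not be definable or stably embedded.

As an application, we obtain additive bounds for the local ranks of Dobrowolski and Hoffmann.
\end{abstract}

\maketitle

\section{Introduction}

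Much of stability theory rests on independence relations and on ranks. Beyond simple theories the known independence relations lose some of their axioms, and they lose different ones in different places. Forking need not be symmetric in NTP$_2$ theories, while Kim-independence need not be base monotone in NSOP$_1$ theories. Dobrowolski and Hoffmann \cite{DH} suggested that ranks may cope better with passing from one class to another. They introduced local ranks which are finite in NSOP$_1$ theories and which, in every theory, are bounded by \emph{burden}.

Burden is the natural place to test this idea. Adler \cite{Adler} defined it, following Shelah, for every type in every theory. In NIP theories it is the dp-rank, and in simple theories it is the supremum of the weights of the extensions of a type. To serve as a dimension, it should satisfy
\begin{equation}\label{eq:sub}
\bdn(ab/C)\leqslant\bdn(a/C)+\bdn(b/Ca).
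\end{equation}
For simple theories this follows from the properties of weight. For NIP theories it is a theorem of Kaplan, Onshuus and Usvyatsov \cite{KOU}. Takahashi \cite{Tak} proved it for theories with dependent dividing, all of which are NTP$_2$. In an arbitrary theory the best bound was Chernikov's sub-multiplicativity \cite{Che},
$$\bdn(ab/C)+1\leqslant(\bdn(a/C)+1)(\bdn(b/Ca)+1).$$
Chernikov conjectured \eqref{eq:sub} for NTP$_2$ theories \cite[Conjecture 2.7]{Che} and asked whether it holds in arbitrary theories. The same question is raised in \cite[Section 5]{BYC}. We answer it.

\begin{thmA}
The inequality \eqref{eq:sub} holds for all finite tuples $a,b$ and all sets $C$, in every complete first-order theory.
\end{thmA}

A type of finite burden is NTP$_2$, but the parameters of its inp-patterns may come from a part of the structure about which nothing is known. The type need not be definable or stably embedded, so we cannot simply pass to the induced structure. Our second theorem removes this obstacle. Here $\FC$ is the monster model.

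\begin{thmB}
Let $P\in S(C)$ be an NTP$_2$ type in an arbitrary theory.
\begin{enumerate}
\item Let $M\supseteq C$ be a model. If a global extension of $P$ forks over $M$, then so does its restriction to $M\cup P(\FC)$.
\item If $P$ has an inp-pattern of depth $\kappa$, then it has one of depth $\kappa$ whose formulae are over some model and whose rows consist of tuples of realizations of $P$.
\end{enumerate}
\end{thmB}

The counterpart of (2) for dp-rank is due to Kaplan and Simon \cite{KS} in NTP$_2$ theories, and to Chernikov \cite{Che} in general. The assumption on $P$ cannot be dropped from (1), see Example \ref{ex:feq}.

Let us describe the proofs. A type has TP$_2$ as soon as every finite colouring of one indiscernible sequence of its realizations can be separated by a uniformly inconsistent family of definable sets. If Theorem B(1) fails, we get disjoint definable sets which all look generic to the parameters from $P$. We try to separate a given colouring by choosing the points one at a time from these sets. If some step is impossible, the obstruction gives another family which separates every colouring. Theorem B(2) then reduces Theorem A to patterns whose parameters have NTP$_2$ types. For these we use two partial forms of symmetry of forking, and delete rows from the pattern one by one.

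We build on the forking calculus of Chernikov and Kaplan \cite{CK}, Ben Yaacov and Chernikov \cite{BYC} and Simon \cite{Simon}, and on the Kim-strict types of Kruckman and Ramsey \cite{KR}. The use of invariant types all of whose powers are heirs follows Hanson \cite{Hanson}. Continuing the rows of an array by limit types, in order to delete few of them, goes back to \cite{KOU}.

Section \ref{sec:basics} collects definitions and the quoted results. Section \ref{sec:forking} develops forking inside an NTP$_2$ type. Theorem B is proved in Section \ref{sec:internal} and Theorem A in Section \ref{sec:sub}. Section \ref{sec:further} contains consequences, an example and a question.

\section{Basics about burden}\label{sec:basics}

Let $\FC$ be a monster model of a complete, possibly many-sorted, $\CL$-theory $T$. \textbf{We make no assumption on $T$.} Sets, models and tuples are small, and tuples may be infinite. We fix a set $C$, and every model $M\preceq\FC$ is assumed to contain $C$.

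The symbol $\ind$ denotes non-forking. We use its properties valid in all theories (see \cite[Chapter 5]{Cas}): invariance, monotonicity, finite character, extension, and left transitivity in the form
\begin{equation}\label{eq:trans}
u\ind_M c\quad\text{and}\quad u'\ind_M cu\qquad\Longrightarrow\qquad uu'\ind_M c.
\end{equation}

A partial type $\pi(x,y)$ is \emph{consistent along} $(b_i)_i$ if $\bigcup_i\pi(x,b_i)$ is consistent. Let $Q$ be the EM-type of an indiscernible sequence over some set. A finite or infinite sequence \emph{has type $Q$} if its finite increasing subsequences realize the types prescribed by $Q$. We use the same words for arrays with mutually indiscernible rows, and we allow finite or empty rows. To \emph{extract} an $A$-indiscernible sequence from a long one means to apply the Erd\H{o}s--Rado theorem as in \cite[Proposition 1.6]{Cas}. Thus each finite increasing subtuple of the new sequence is conjugate over $A$ to one of the old sequence.

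\begin{definition}
An \emph{inp-pattern of depth $\kappa$} in a partial type $\pi(x)$ consists of formulae $\varphi_t(x,y_t)$, numbers $k_t<\omega$ and rows $(b_{t,i})_{i<\omega}$, for $t<\kappa$, such that
\begin{itemize}
\item $\{\varphi_t(x,b_{t,i})\;|\;i<\omega\}$ is $k_t$-inconsistent for each $t$,
\item $\pi(x)\cup\{\varphi_t(x,b_{t,f(t)})\;|\;t<\kappa\}$ is consistent for each $f:\kappa\to\omega$.
\end{itemize}
The \emph{burden} $\bdn(\pi)$ is the supremum of the depths of such patterns, and $\bdn(a/A):=\bdn(\tp(a/A))$. The type $\pi$ is \emph{NTP$_2$} if it has no pattern of depth $\omega$ with $\varphi_t$ and $k_t$ independent of $t$. Equivalently, $\bdn(\pi)<\infty$.
\end{definition}

By Ramsey's theorem and compactness, the rows of a pattern can be taken mutually indiscernible over any given set, and indexed by any infinite linear order.

\begin{fact}[{\cite[Theorem 2.5]{Che}}]\label{fact:mult}
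If $\tp(ab/C)$ has an inp-pattern of depth $\kappa_1\times\kappa_2$, then $\tp(a/C)$ has one of depth $\kappa_1$ or $\tp(b/Ca)$ has one of depth $\kappa_2$.
\end{fact}

\begin{definition}
A tuple is \emph{tame} if each of its finite subtuples has an NTP$_2$ type over $C$. A partial type in $x$, possibly with parameter variables, is \emph{tame} if it contains $\tp(a/C)$ for some tame $a$.
\end{definition}

By Fact \ref{fact:mult}, a concatenation of tame tuples is tame. We will use tameness mostly in the following two ways.

\begin{definition}
Let $Q$ be the EM-type of an $M$-indiscernible sequence and let $\varphi(x,y)\in\CL(M)$. We say that $\varphi$ \emph{$k$-separates} a colouring $\chi:N\to n$ on $Q$, where $N,n<\omega$, if there are $(e_i)_{i<N}$ of type $Q$ and $c_0,\ldots,c_{n-1}$ such that $\{\varphi(x,c_j)\;|\;j<n\}$ is $k$-inconsistent and $\models\varphi(e_i,c_{\chi(i)})$ for all $i<N$.
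\end{definition}

\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item Let $\pi(x,y)$ be a tame partial type over $M$. Let $(b^i_j)_{j<\omega}$, for $i<\omega$, be $M$-indiscernible sequences of the same type over $M$, along which $\pi$ is inconsistent. Then $\pi$ is inconsistent along some path $(b^i_{f(i)})_{i<\omega}$.
\item Let $Q$ be the EM-type of an $M$-indiscernible sequence of tame tuples. Then there are no $\varphi$ and $k$ such that $\varphi$ $k$-separates every colouring on $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness, a single finite conjunction from $\pi$ is $k$-inconsistent along all rows, for some $k$. Now use the definition of NTP$_2$.

(2) Suppose otherwise. Fix $n$ and a sequence $(e_f)_{f\in n^n}$ of type $Q$. For $i<n$ the colouring $f\mapsto f(i)$ is $k$-separated by some $(c^i_j)_{j<n}$. After an automorphism over $M$, it is separated on this same sequence. Then $e_f$ satisfies $\varphi(x,c^i_{f(i)})$ for all $i<n$. As $n$ is arbitrary, compactness contradicts tameness.
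\end{proof}

Let $\fq$ be a global $M$-invariant type. A \emph{Morley sequence of $\fq$ over $B\supseteq M$} is a sequence with $b_i\models\fq|Bb_{<i}$. If $B$ is not mentioned, then $B=M$. Products $\fq_1\otimes\cdots\otimes\fq_m$ are realized from left to right. We say that $\fq$ is
\begin{itemize}
\item a \emph{coheir} if it is finitely satisfiable in $M$,
\item an \emph{heir} if $\tp(d/Mb)$ is finitely satisfiable in $M$ whenever $b\models\fq|Md$,
\item \emph{Kim-strict} if $\tp(d/Mb)$ does not Kim-fork over $M$ whenever $b\models\fq|Md$.
\end{itemize}
Recall that a formula Kim-divides over $M$ if it is inconsistent along a Morley sequence of some global $M$-invariant extension of the type of its parameter. It Kim-forks if it implies a finite disjunction of such formulae. Invariant heirs are Kim-strict, and so are restrictions of Kim-strict types to subtuples.

\begin{fact}[{\cite[Theorem 2.26]{KR}}]\label{fact:KR}
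In any theory, every type over a model $M$ has a Kim-strict global $M$-invariant extension.
\end{fact}

\begin{remark}\label{rem:uniform}
An extension of a given type over $M$ is invariant and Kim-strict if and only if it contains a certain set of formulae, and likewise for coheirs. So Fact \ref{fact:KR} holds for infinite tuples by compactness.

For the type of an $M$-indiscernible sequence $(b_j)_{j<\omega}$, these sets are closed under increasing substitutions of variables. By Ramsey's theorem, such a type therefore has a coheir extension, and also a Kim-strict extension, which is \emph{uniform}: it says that $(y_j)_{j<\omega}$ is indiscernible over $\FC$. A Morley sequence of a uniform invariant type is an array whose rows are mutually indiscernible over $M$. Each path through it is a Morley sequence of the restriction of the type to one variable.
\end{remark}

\begin{lemma}\label{lem:place}
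Let $\fq$ be an $M$-invariant heir, let $(b_s)_s$ be any small family of realizations of $\fq|M$, and let $d$ be a tuple. Then there is $d'\equiv_M d$ such that $b_s\models\fq|Md'$ for every $s$.
\end{lemma}

\begin{proof}
Take $b\models\fq|Md$ and extend $\tp(d/Mb)$ to a global coheir. Let $d'$ realize it over $M$ and all $b_s$. By invariance, $d'b_s\equiv_M db$.
\end{proof}

\section{Forking in NTP$_2$ types}\label{sec:forking}

\subsection{Chain condition and amalgamation}
For NTP$_2$ theories, the next three propositions are due to Chernikov and Kaplan \cite{CK}, to Ben Yaacov and Chernikov \cite{BYC}, and to Simon \cite{Simon}, respectively. Chernikov \cite[Section 4]{Che} observed that the results of \cite{CK} localize to a type. We need all three with arbitrary parameters, so we include proofs, adapted from these papers.

\begin{proposition}\label{prop:kim}
Let $\pi(x,y)$ be a tame partial type over $M$ and let $\fq\supseteq\tp(b/M)$ be Kim-strict. The following are equivalent.
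\begin{enumerate}
\item $\pi(x,b)$ does not fork over $M$.
\item $\pi(x,b)$ does not divide over $M$.
\item $\pi$ is consistent along Morley sequences of $\fq$.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (1)$\Rightarrow$(2)$\Rightarrow$(3).

(3)$\Rightarrow$(2). Suppose that $\pi$ is inconsistent along an $M$-indiscernible sequence starting with $b$. Take a uniform coheir extension of its type, and let $\fr$ be the restriction to one variable. By Remark \ref{rem:uniform} and Lemma \ref{lem:tame}(1), $\pi$ is inconsistent along Morley sequences of $\fr$.

We choose Morley sequences $R^0,R^1,\ldots$ of $\fr$ such that every entry of $R^i$ realizes $\fq|MR^{<i}$. This is possible: if $b'\models\fq|MR^{<i}$, then $\tp(R^{<i}/Mb')$ does not Kim-fork, so it is consistent along Morley sequences of $\fr$, and we apply an automorphism. Every path through these rows is a Morley sequence of $\fq$. By Lemma \ref{lem:tame}(1), (3) fails.

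(2)$\Rightarrow$(1). Suppose that $\pi(x,b)\vdash\bigvee_{l<n}\psi_l(x,d)$. By (2), $\pi$ is consistent along a Morley sequence of a Kim-strict extension of $\tp(bd/M)$. By the pigeonhole principle, so is $\pi\cup\{\psi_l\}$ for some $l$. By (3)$\Rightarrow$(2), this $\psi_l(x,d)$ does not divide over $M$.
\end{proof}

\begin{proposition}\label{prop:chain}
Let $\pi(x,y)$ be a tame partial type over $M$ and let $(b_i)_i$ be an infinite $M$-indiscernible sequence. If $\pi(x,b_0)$ does not fork over $M$, then neither does $\bigcup_i\pi(x,b_i)$.
\end{proposition}

\begin{proof}
We may assume that the index set is $\omega$. By passing repeatedly to consecutive pairs, it is enough to show that $\pi(x,b_0)\cup\pi(x,b_1)$ does not fork. Suppose that it does.

Let $((b^j_i)_{i<\omega})_{j<\omega}$ be a Morley sequence of a uniform Kim-strict extension of $\tp((b_i)_{i<\omega}/M)$. By Proposition \ref{prop:kim}, there is $k$ such that $\bigcup_{j<k}\big(\pi(x,b^j_0)\cup\pi(x,b^j_1)\big)$ is inconsistent. Put
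$$B^l_i:=(b^j_i)_{lk\leqslant j<(l+1)k},\qquad\Pi(x,y_0,\ldots,y_{k-1}):=\bigcup_{j<k}\pi(x,y_j).$$
The rows $(B^l_i)_{i<\omega}$ are $M$-indiscernible, have the same type over $M$, and $\Pi$ is inconsistent along them. But the entries $b^j_i$ on any path form an $M$-indiscernible sequence of conjugates of $b_0$, so $\Pi$ is consistent along every path. This contradicts Lemma \ref{lem:tame}(1).
\end{proof}

\begin{proposition}\label{prop:amal}
Let $\pi,\pi'$ be partial types over $M$ whose union is tame. Suppose that $\pi(x,u)\cup\pi'(x,v)$ does not fork over $M$. If $v'\equiv_M v$ and $v'\ind_M u$, then $\pi(x,u)\cup\pi'(x,v')$ does not fork over $M$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} \textit{if $u'\equiv_M u$ and $v\ind_M uu'$, then $\pi(x,u')\cup\pi'(x,v)$ does not fork over $M$.}

Let $u''$ realize over $Muu'$ a coheir extension of $\tp(u/M)$. By extension we may assume that $v\ind_M uu'u''$. Each of the pairs $(u,u'')$ and $(u'',u')$ starts an $M$-indiscernible sequence. So it is enough to treat the case where $u=u_0$ and $u'=u_1$ for an $M$-indiscernible sequence $(u_i)_{i<\omega}$.

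Since $\tp(v/Mu_0u_1)$ does not divide, we may assume that $vu_{2i}u_{2i+1}\equiv_M vu_0u_1$ for all $i$. The sequence $u_i,u_{i+1},\ldots$ is conjugate over $M$ to $u_0,u_1,u_3,u_5,\ldots$. Hence there are $v_i$ with
$$u_iv_i\equiv_M uv,\qquad u_jv_i\equiv_M u'v\quad\text{for }j>i.$$
By Ramsey's theorem and compactness, there is an $M$-indiscernible sequence $(u_iv_i)_{i<\omega}$ with these two properties. By Proposition \ref{prop:chain}, $\pi(x,u_1)\cup\pi'(x,v_0)$ does not fork over $M$, as required.

\textbf{Step 2.} Choose a long sequence $(u_\alpha v_\alpha)_\alpha$ with
$$v_\alpha\equiv_{Mu}v',\qquad v_\alpha\ind_M uu_{<\alpha},\qquad u_\alpha v_\alpha\equiv_M uv.$$
Extracting, we may assume that it is $Mu$-indiscernible. By Proposition \ref{prop:chain}, $\pi(x,u_0)\cup\pi'(x,v_1)$ does not fork over $M$. Since $v_1\ind_M uu_0$, Step 1 allows us to replace $u_0$ by $u$. Finally, $v_1\equiv_{Mu}v'$.
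\end{proof}

\subsection{Arrays and shuffling}
We first find a model over which a given array is generated by heirs.

\begin{lemma}\label{lem:model}
Let $(I_t)_{t<\kappa}$ be infinite sequences, mutually indiscernible over $A\supseteq C$. There are a model $M\supseteq A$ and global coheirs $\fq_t$ over $M$, for $t<\kappa$, such that:
\begin{enumerate}
\item the sequences $I_t$ are mutually indiscernible over $M$; let $\Sigma$ be their EM-type over $M$;
\item if an array has type $\Sigma$ and $e$ realizes $\fq_t$ over $M$ and this array, then appending $e$ to row $t$ gives an array of type $\Sigma$;
\item $\fq_{t_1}\otimes\cdots\otimes\fq_{t_m}$ is an heir over $M$ whenever $t_1\leqslant\ldots\leqslant t_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider pairs $(N,\Gamma)$, where $N\supseteq A$ is a model and $\Gamma$ is the EM-type over $N$ of a mutually $N$-indiscernible array, extending the given EM-type over $A$. Such pairs exist by Ramsey's theorem, and they are closed under unions of chains. The usual chain construction gives an existentially closed pair $(M,\Sigma)$. This means that for $\theta(\bar y,w)\in\CL(M)$, if $\theta(\bar y,d)\in\Gamma$ for some extension $(N,\Gamma)$, then $\theta(\bar y,d')\in\Sigma$ for some $d'\in M$. Moving $M$ over $A$, we obtain (1).

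By Ramsey's theorem, an EM-type of mutually indiscernible rows over $Md$ extends to one over a model containing $Md$. Therefore:
\begin{enumerate}
\item[($*$)] if an array $\mathbf{I}$ of type $\Sigma$, with infinite rows, is mutually indiscernible over $Md$, then $\tp(d/M\mathbf{I})$ is finitely satisfiable in $M$.
\end{enumerate}

Let $\mathbf{I}$ be the given array. Choose $e_t$ such that appending it to row $t$ preserves the type $\Sigma$. Then $\mathbf{I}$ is mutually indiscernible over $Me_t$, so by ($*$) the type $\tp(e_t/M\mathbf{I})$ extends to a global coheir $\fq_t$. Every finite array of type $\Sigma$ is conjugate over $M$ to a part of $\mathbf{I}$, so (2) follows by invariance.

For (3), fix $d$ and choose successively Morley sequences $J_t$ of $\fq_t$ over $MdJ_{<t}$. The array $(J_t)_{t<\kappa}$ has type $\Sigma$ by (2), and it is mutually indiscernible over $Md$ by invariance. Now apply ($*$).
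\end{proof}

The next lemma turns a periodic arrangement of conditions along an indiscernible sequence into an arbitrary one.

\begin{lemma}\label{lem:shuffle}
Let $Q$ be the EM-type of an indiscernible sequence over $A\supseteq C$, and let $w$ be tame. Let $F_0,\ldots,F_{n-1}$ be families of finite sequences. Assume that each $F_j$ is closed under subsequences and is defined, in each length, by a partial type over $Aw$.

Suppose that for every $m$ there is an infinite sequence of type $Q$ whose consecutive blocks of length $m$ belong to $F_0,\ldots,F_{n-1},F_0,\ldots,F_{n-1},\ldots$. Then for every colouring $\chi:N\to n$ there is $(e_i)_{i<N}$ of type $Q$ such that $(e_i)_{\chi(i)=j}\in F_j$ for all $j<n$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:model} to one sequence $I$ of type $Q$, indexed by $\mathbb{Q}$, and get $M$ and $\fq$. We regard colourings as words in the alphabet $\{0,\ldots,n-1\}$. Given a word $\sigma$ and an increasing subsequence $\bar e$ of $I$ of the same length, let $\pi_\sigma(x,\bar e)$ be the following partial type. It contains $\tp(w/A)$ and says, with $x$ in place of $w$, that for each $j$ the entries of $\bar e$ marked by $j$ form a member of $F_j$.

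Call $\sigma$ \emph{good} if $\pi_\sigma(x,\bar e)$ does not fork over $M$. This does not depend on $\bar e$. It is enough to show that every word is good. Clearly subwords of good words are good.

Put $\sigma_m:=0^m1^m\cdots(n-1)^m$. By assumption, $\pi_{\sigma_m}$ is consistent along consecutive blocks of $I$. These form a Morley sequence of the heir $\fq^{\otimes nm}$. So $\sigma_m$ is good by Proposition \ref{prop:kim}.

\smallskip\noindent\textbf{Claim.}
Let $\sigma\tau$ be good, and let $\sigma'$ be obtained from $\sigma$ by moving all occurrences of a letter $j$ to the end. Then $\sigma'\tau$ is good.

\smallskip\noindent\textit{Proof of the claim.}
Choose subsequences $\bar e^0<\bar e^1<\ldots<\bar e'$ of $I$ with $|\bar e^l|=|\sigma|$ and $|\bar e'|=|\tau|$. The sequence $(\bar e^l\bar e')_{l<\omega}$ is $M$-indiscernible. By Proposition \ref{prop:chain}, $\pi_{\sigma\tau}(x,\bar e^0\bar e')\cup\pi_{\sigma\tau}(x,\bar e^1\bar e')$ does not fork over $M$. Keep the conditions on the letters other than $j$ from the first type, and the condition on $j$ from the second. What remains is an instance of $\pi_{\sigma'\tau}$. This proves the claim.

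\smallskip
We show by induction on $|\tau|$ that $\sigma_m\tau$ is good for all $m$. Suppose that $\sigma_{m+1}\tau$ is good, and let $j<n$. Moving $j$ to the end of $\sigma_{m+1}$ gives a good word $\sigma j\tau$, where $\sigma$ contains each letter at least $m$ times. Now move $0,1,\ldots,n-1$, in turn, to the end of $\sigma$. The resulting good word has $\sigma_mj\tau$ as a subword.
\end{proof}

\section{Forking vs internal parameters}\label{sec:internal}

Fix an NTP$_2$ type $P\in S(C)$ in finitely many variables, and a model $M$.

\begin{definition}
A tuple is \emph{internal} if it is a concatenation of realizations of $P$. A formula is \emph{negligible} if it forks over $M$ and has the form $\psi(x,v)$ with $\psi\in\CL(M)$ and $v$ internal. A partial type is \emph{wide} if it implies no negligible formula. For internal $u$ and arbitrary $c$, we write $u\ind^P_M c$ if $\tp(u/Mc)$ is wide.
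\end{definition}

Internal tuples are tame. Negligible formulae are closed under disjunctions and under conjugation over $M$. So every wide partial type extends to a wide global type, and conjugates over $M$ of wide types are wide. Also, $u\ind^P_M c$ holds if and only if for every internal $v$ there is $u'\equiv_{Mc}u$ with $u'\ind_M v$. Using this twice, together with \eqref{eq:trans}, we get for internal $u,u'$:
\begin{equation}\label{eq:transP}
u\ind^P_M c\quad\text{and}\quad u'\ind^P_M cu\qquad\Longrightarrow\qquad uu'\ind^P_M c.
\end{equation}

We do not yet know that wide types satisfy the chain condition. Nevertheless, they satisfy a version of Proposition \ref{prop:amal}. This is the main point of the section.

\begin{lemma}\label{lem:flip}
Let $\fp$ be a wide global extension of $P$. Let $u'$ be internal and write $r(x,u'):=\fp|Mu'$. If $u\equiv_M u'$ and $u\ind^P_M c$, then $(\fp|Mc)\cup r(x,u)$ is wide.
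\end{lemma}

\begin{proof}
Suppose not. Then there are $\varphi(x,c)\in\fp$, $\theta(x,u)\in r(x,u)$ and a negligible $\psi(x,v)$ such that $\varphi(x,c)\wedge\theta(x,u)\vdash\psi(x,v)$. Since $u\ind^P_M c$, we can choose $w_j=u_jv_j$, for $j<\omega$, with
$$w_j\equiv_{Mc}uv,\qquad u_j\ind_M w_{<j}.$$
Put $w:=(w_j)_{j<\omega}$ and $\theta'(x,w_j):=\theta(x,u_j)\wedge\neg\psi(x,v_j)$. Then
\begin{equation}\label{eq:disj}
\varphi(x,c)\wedge\theta'(x,w_j)\quad\text{is inconsistent for every }j.
\end{equation}

Take a long sequence with $z_\alpha\models\fp|Mcwu'z_{<\alpha}$, and extract an $Mcwu'$-indiscernible sequence $(e_i)_{i<\omega}$. Each $e_i$ satisfies $\varphi(x,c)$ and $\theta(x,u')$. As $\fp$ is wide, $e_i\ind_M wu'e_{<i}$. Let $Q$ be the EM-type of $(e_i)_{i<\omega}$ over $M$. Let $F_j$ consist of the finite sequences which have the EM-type of $(e_i)_{i<\omega}$ over $Mw_{<j}$ and all of whose entries satisfy $\theta'(x,w_j)$.

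\smallskip\noindent\textbf{Claim.}
Let $j,m<\omega$ and let $L$ be a finite sequence of type $Q$ with $L\ind_M w$. Then there is $Y\in F_j$ of length $m$ such that $LY$ has type $Q$ and $LY\ind_M w$.

\smallskip\noindent\textit{Proof of the claim.}
Let $L'Y'$ be an initial segment of $(e_i)_{i<\omega}$ with $|L'|=|L|$ and $|Y'|=m$. By \eqref{eq:trans} we have $Y'\ind_M wu'L'$. Hence the following type in $\bar y=(y_l)_{l<m}$ does not fork over $M$:
$$\tp(Y'/Mw_{<j}L')\,\cup\,\{\theta(y_l,u')\;|\;l<m\}.$$
By extension, choose $u^*\equiv_{Mw_{<j}}u_j$ with $u^*\ind_M w_{<j}L'$. By Proposition \ref{prop:amal} we may replace $u'$ by $u^*$. Apply an automorphism over $Mw_{<j}$ taking $u^*$ to $u_j$, and let $L''$ be the image of $L'$. The formulae $\psi(y_l,v_j)$ fork over $M$, so we may add their negations. It follows that the partial type
$$\text{``}\bar y\in F_j\text{''}\ \cup\ \text{``}L''\bar y\text{ has type }Q\text{''}$$
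does not fork over $M$. Its first part is over $Mw$ and its second part is over $ML''$. Since $L\equiv_M L''$ and $L\ind_M w$, Proposition \ref{prop:amal} allows us to replace $L''$ by $L$. Take a realization $Y$ with $Y\ind_M wL$ and use \eqref{eq:trans}. This proves the claim.

\smallskip
Let $\chi:N\to n$ be a colouring. Iterating the claim, starting with the empty sequence, we obtain the hypothesis of Lemma \ref{lem:shuffle} for $F_0,\ldots,F_{n-1}$. So there is a sequence of type $Q$ whose part $L_j$ of colour $j$ belongs to $F_j$ for each $j<n$.

Now $L_j$ is conjugate over $Mw_{<j}$ to an initial segment of $(e_i)_{i<\omega}$. Hence there is $c_j\equiv_{Mw_{<j}}c$ such that all entries of $L_j$ satisfy $\varphi(x,c_j)$. By \eqref{eq:disj}, $\varphi(x,c_j)$ is inconsistent with $\theta'(x,w_i)$ for $i<j$. Thus the formulae
$$\varphi(x,c_j)\wedge\theta'(x,w_j),\qquad j<n,$$
are pairwise inconsistent, and the $j$th one holds on $L_j$. So a single formula $2$-separates every colouring on $Q$, contrary to Lemma \ref{lem:tame}(2).
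\end{proof}

We can now prove the two parts of Theorem B.

\begin{theorem}\label{thm:internal}
A wide global extension of $P$ does not fork over $M$.
\end{theorem}

\begin{proof}
Let $\fp\supseteq P$ be wide and global. If it forks over $M$, then it contains a formula $\varphi(x,b)$ which divides over $M$. Let $c=(b_j)_{j<\omega}$ be conjugates of $b$ over $M$ such that $\{\varphi(x,b_j)\;|\;j<\omega\}$ is $k$-inconsistent. Let $\fp_j$ be a conjugate of $\fp$ over $M$ containing $\varphi(x,b_j)$.

Extract an $M$-indiscernible sequence from a long sequence with $z_\alpha\models\fp|Mz_{<\alpha}$, and let $Q$ be its EM-type over $M$. For each $m$ there is $u'$ of length $m$ and type $Q$ such that $\fp$ contains the condition ``$u'x$ has type $Q$''. By conjugation, the same is true of each $\fp_j$.

Let $\chi:N\to n$ be a colouring. By induction on $m\leqslant N$ we choose $e_{<m}$ of type $Q$ such that
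$$e_{<m}\ind^P_M c\qquad\text{and}\qquad\models\varphi(e_i,b_{\chi(i)})\quad\text{for }i<m.$$
Suppose that $m<N$ and $e_{<m}$ is given. By Lemma \ref{lem:flip}, applied to $\fp_{\chi(m)}$ and $u=e_{<m}$, the partial type
$$(\fp_{\chi(m)}|Mc)\ \cup\ \text{``}e_{<m}x\text{ has type }Q\text{''}$$
is wide. Let $e_m$ realize a wide completion of it over $Mce_{<m}$. By \eqref{eq:transP}, $e_{\leqslant m}\ind^P_M c$.

Thus $\varphi$ $k$-separates every colouring on $Q$, contrary to Lemma \ref{lem:tame}(2).
\end{proof}

\begin{theorem}\label{thm:witness}
If $P$ has an inp-pattern of depth $\kappa$, then it has one of depth $\kappa$ whose formulae are over some model and whose rows consist of finite internal tuples.
\end{theorem}

\begin{proof}
Let the given pattern have formulae $\varphi_t$ and mutually $C$-indiscernible rows, with first column $(b_t)_{t<\kappa}$. Take $M$ and $(\fq_t)_{t<\kappa}$ from Lemma \ref{lem:model}.

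Each $\varphi_t(x,b_t)$ divides over $M$. By Theorem \ref{thm:internal}, $P\cup\{\varphi_t(x,b_t)\}$ is not wide, so it implies a negligible formula $\psi_t(x,v_t)$. By Proposition \ref{prop:kim}, there is an $M$-indiscernible sequence $R_t=(b^j_tv^j_t)_{j<\omega}$ of conjugates of $b_tv_t$ along which $P\cup\{\psi_t\}$ is inconsistent. After conjoining a formula from $P$ to $\psi_t$, the set $\{\psi_t(x,v^j_t)\;|\;j<\omega\}$ is $k_t$-inconsistent for some $k_t$.

Using Lemma \ref{lem:place} and an automorphism, replace the rows $R_t$ successively by conjugates over $M$ so that $b^j_t\models\fq_t|MR_{<t}$ for all $j$. By Lemma \ref{lem:model}(2), for every $f:\kappa\to\omega$ we have
$$(b_t^{f(t)})_{t<\kappa}\equiv_M(b_t)_{t<\kappa}.$$
So $P\cup\{\varphi_t(x,b_t^{f(t)})\;|\;t<\kappa\}$ is consistent, and it implies each $\psi_t(x,v_t^{f(t)})$. Hence the formulae $\psi_t$ and the rows $(v^j_t)_{j<\omega}$ form the required pattern.
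\end{proof}

\section{Sub-additivity}\label{sec:sub}

Forking is not symmetric for tame tuples. We will use two substitutes for symmetry. The first applies when a tuple is followed by a generic continuation of its Morley sequence. The second, which is Step 1 of Proposition \ref{prop:delete}, applies when it is preceded by the rest of its sequence.

\begin{lemma}\label{lem:sym}
Let $\fq$ be a global $M$-invariant type all of whose finite powers are heirs. Let $b\models\fq|M$ and $c$ be tame, and let $J$ be a Morley sequence of $\fq$ over $Mbc$ of length $\omega$. If $c\ind_M bJ$, then $b\ind_M c$.
\end{lemma}

\begin{proof}
Suppose that $\tp(b/Mc)$ forks over $M$. By Proposition \ref{prop:kim}, there are $\psi(y,c)\in\tp(b/Mc)$ and a sequence $R$, of length $\omega$, of conjugates of $c$ over $M$ along which $\psi$ is $k$-inconsistent. Let $Q$ be the EM-type over $M$ of Morley sequences of $\fq$.

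\smallskip\noindent\textbf{Claim 1.}
Let $c'\equiv_M c$ and let $L$ be a finite Morley sequence of $\fq$ over $Mc'$. Then realizations of $\psi(y,c')$ can be inserted into $L$, at any finitely many prescribed positions, so that the resulting sequence has type $Q$.

\smallskip\noindent\textit{Proof of Claim 1.}
Let $F_0$ consist of the finite Morley sequences of $\fq$ over $Mc$, and $F_1$ of the finite sequences of realizations of $\psi(y,c)$. The type $\tp(c/MbJ)$ does not divide over $M$. So for each $m$ there is an infinite sequence of type $Q$ made of blocks of length $m+1$, each conjugate over $Mc$ to $b$ followed by the first $m$ entries of $J$. Deleting entries, we obtain the hypothesis of Lemma \ref{lem:shuffle}. Its conclusion is the claim for $c'=c$ and some $L$ of the given length. All pairs $(L,c')$ of that length are conjugate over $M$, which proves Claim 1.

\smallskip\noindent\textbf{Claim 2.}
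Let $\chi:N\to n$ be a colouring. There are rows $R_j=(c_{j,l})_{l<\omega}\equiv_M R$, for $j<n$, with the following property. For every $f:n\to\omega$ there is $(e_i)_{i<N}$ of type $Q$ such that $\models\psi(e_i,c_{j,f(j)})$ whenever $\chi(i)=j$.

\smallskip\noindent\textit{Proof of Claim 2.}
We add the colours one at a time. Suppose that we have $R_0,\ldots,R_{j-1}$ and, for each $f:j\to\omega$, a suitable sequence $L_f$ indexed by the positions of colours less than $j$. Apply Lemma \ref{lem:place} to the appropriate power of $\fq$. It gives $R_j\equiv_M R$ such that every $L_f$ is a Morley sequence of $\fq$ over $MR_j$. For each $f$ and $l$, use Claim 1 with $c'=c_{j,l}$ to insert the entries of colour $j$ into $L_f$. This proves Claim 2.

\smallskip
As $b$ is tame, compactness gives $d\geqslant k$ and $\rho(y)\in\tp(b/C)$ such that there is no $d\times d$ array of instances of $\psi$ with $k$-inconsistent rows and with every path consistent with $\rho$.

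Fix $\chi:N\to n$ and take the rows from Claim 2. By the finite product Ramsey theorem, there are $d$-element sets $X_0,\ldots,X_{n-1}\subseteq\omega$ such that for each $d$-element set $Y\subseteq n$, the consistency of
$$\{\rho(y)\}\cup\{\psi(y,c_{j,f(j)})\;|\;j\in Y\}$$
does not depend on $f\in\prod_{j<n}X_j$. By the choice of $d$, these sets are all inconsistent. Taking any such $f$, we see that $\rho\wedge\psi$ $d$-separates $\chi$ on $Q$. Since $\rho$ and $d$ do not depend on $\chi$, this contradicts Lemma \ref{lem:tame}(2).
\end{proof}

\begin{proposition}\label{prop:delete}
Let $A\supseteq C$ and let $a$ be tame. Let $(b_{t,i})_{i\in\Zz}$, for $t<n$, be mutually $A$-indiscernible sequences of tame tuples. Then there are $S\subseteq n$ and $a^*$ such that $n-|S|\leqslant\bdn(a/A)$ and
$$a^*(b_{t,f(t)})_{t\in S}\equiv_A a(b_{t,0})_{t\in S}\qquad\text{for every }f:S\to\Zz.$$
\end{proposition}

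\begin{proof}
Take $M$, $\Sigma$ and $(\fq_t)_{t<n}$ from Lemma \ref{lem:model}. Write
$$b_t:=b_{t,0},\qquad E_t:=(b_{t,i})_{i<0},\qquad E:=(E_t)_{t<n}.$$
Define $S$ recursively by
$$t\in S\quad\iff\quad b_t\ind_M c_t,\qquad\text{where }c_t:=aE(b_s)_{s\in S,\,s<t}.$$
The tuples $c_t$ are tame.

\smallskip
\textbf{Step 1:} \textit{the rows in $S$.}
Put $\bar b_i:=(b_{t,i})_{t\in S}$ and $\fq_S:=\bigotimes_{t\in S}\fq_t$. By Lemma \ref{lem:model}, $\fq_S$ is an heir, and $(\bar b_i)_{i\in\Zz}$ has the EM-type over $M$ of a Morley sequence of $\fq_S$. By \eqref{eq:trans}, $\bar b_0\ind_M aE$.

We construct a Morley sequence $(d_m)_{m<\omega}$ of $\fq_S$ with $d_m\equiv_{Ma}\bar b_0$ and $d_{<m}\ind_M a$. Suppose that $d_{<m}$ is given. The tame type
$$\tp(\bar b_0/Ma)\,\cup\,\tp(\bar b_0/M\bar b_{-m}\ldots\bar b_{-1})$$
does not fork over $M$. By Proposition \ref{prop:amal}, we may replace $\bar b_{-m}\ldots\bar b_{-1}$ by $d_{<m}$. Let $d_m$ realize the resulting type with $d_m\ind_M ad_{<m}$. Then $d_{\leqslant m}\ind_M a$ by \eqref{eq:trans}.

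Thus $p(x,\bar b_0):=\tp(a/M\bar b_0)$ is consistent along a Morley sequence of $\fq_S$. By Proposition \ref{prop:kim}, it does not fork over $M$. Each row is indiscernible over $M$ and the other rows, so we can apply Proposition \ref{prop:chain} to the rows in $S$, one after another. It follows that
$$\bigcup_{f:S\to\Zz}p\big(x,(b_{t,f(t)})_{t\in S}\big)$$
does not fork over $M$. Let $a^*$ realize it.

\smallskip
\textbf{Step 2:} \textit{the remaining rows.}
Choose successively Morley sequences $J_t$ of $\fq_t$ over $MaE(b_s)_{s<n}J_{<t}$, of length $\omega$. By Lemma \ref{lem:model}(2), the array with rows $E_tb_tJ_t$ has type $\Sigma$.

Let $t\notin S$. By Lemma \ref{lem:sym}, $\tp(c_t/Mb_tJ_t)$ forks over $M$. So we can cut $b_tJ_t$ into consecutive blocks $B_{t,0},B_{t,1},\ldots$, of some finite length $m_t$, such that $\tp(c_t/MB_{t,0})$ forks over $M$. The blocks form a Morley sequence of the heir $\fq_t^{\otimes m_t}$. By Proposition \ref{prop:kim}, this type is inconsistent along them. Hence there is a formula $\psi_t(x,y)$ over $D:=ME\bar b_0$ such that
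$$\models\psi_t(a,B_{t,0})\qquad\text{and}\qquad\{\psi_t(x,B_{t,i})\;|\;i<\omega\}\text{ is inconsistent.}$$
The sequences $(B_{t,i})_{i<\omega}$, for $t\notin S$, are mutually indiscernible over $D$. Therefore they form an inp-pattern in $\tp(a/D)$, and $n-|S|\leqslant\bdn(a/A)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $k:=\bdn(a/C)$ and $l:=\bdn(b/Ca)$. If one of them is $\infty$, there is nothing to prove. If $\lambda:=\max(k,l)$ is an infinite cardinal, apply Fact \ref{fact:mult} with $\kappa_1=\kappa_2=\lambda^+$.

So assume that $k$ and $l$ are finite. By Fact \ref{fact:mult}, $P(x,y):=\tp(ab/C)$ has finite burden, hence it is NTP$_2$. Suppose that $P$ has an inp-pattern of depth $n$. By Theorem \ref{thm:witness}, we may assume that its formulae $\varphi_t(x,y,z_t)$ are over a model $A\supseteq C$ and that its rows $(v_{t,i})_{i\in\Zz}$ consist of internal, hence tame, tuples. We may also assume that the rows are mutually indiscernible over $A$. After an automorphism over $C$, we have $\models\varphi_t(a,b,v_{t,0})$ for all $t<n$.

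Take $S$ and $a^*$ from Proposition \ref{prop:delete}. Then $n-|S|\leqslant\bdn(a/A)\leqslant k$. For every $f:S\to\Zz$, the set
$$P(a^*,y)\,\cup\,\{\varphi_t(a^*,y,v_{t,f(t)})\;|\;t\in S\}$$
is consistent, since it is conjugate over $A$ to a set realized by $b$. The rows remain inconsistent after substituting $a^*$ for $x$. So $P(a^*,y)$ has an inp-pattern of depth $|S|$. This type is a conjugate of $\tp(b/Ca)$, hence $|S|\leqslant l$ and $n\leqslant k+l$.
\end{proof}

\section{Further consequences}\label{sec:further}

Theorem A gives burden the usual properties of a dimension on definable sets.

\begin{corollary}\label{cor:dim}
Let $X$ and $Y$ be non-empty definable sets in an arbitrary theory.
\begin{enumerate}
\item If $X$ and $Y$ have finite burden, then $\bdn(X\times Y)=\bdn(X)+\bdn(Y)$. In particular, $\bdn(X^n)=n\cdot\bdn(X)$.
\item If $f:X\to Y$ is definable and all its fibres have burden at most $l$, then $\bdn(X)\leqslant\bdn(Y)+l$.
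\item If $H\leqslant G$ are definable groups, then $\bdn(G)\leqslant\bdn(H)+\bdn(G/H)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let everything be defined over $C$. A pattern in $X$ with mutually $C$-indiscernible rows is a pattern in $\tp(a/C)$, for any $a\in X$ satisfying its first column. So (2) follows from Theorem A applied to the pair $(f(a),a)$. This gives the upper bound in (1), and the lower bound is obtained by putting together a pattern in $X$ and a pattern in $Y$. For (3), apply (2) to $G\to G/H$ in $T^{eq}$.
\end{proof}

In \cite[Section 6]{DH} it is shown that the local ranks $\tilde D_Q$ satisfy $\tilde D_Q(\pi)\leqslant\bdn(\pi)$ in every theory, and that they agree with the ranks $D_Q$ in NSOP$_1$ theories.

\begin{corollary}
Let $X_1,\ldots,X_n$ be definable sets of finite burden and let $\pi$ be a partial type implying $x\in X_1\times\cdots\times X_n$. Then $\tilde D_Q(\pi)\leqslant\sum_i\bdn(X_i)$ for every $Q$. If $T$ is NSOP$_1$, the same bound holds for $D_Q$.
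\end{corollary}

For sets of burden one, this replaces the bound $2^n-1$ given by sub-multiplicativity with $n$.

The next example shows that Theorem B(1) needs its hypothesis, even in NSOP$_1$ theories.

\begin{example}\label{ex:feq}
Let $T$ be the model completion of the theory of a sort of objects and a sort of parameters, in which each parameter $e$ gives an equivalence relation $E_e$ on the objects. It is NSOP$_1$ and eliminates quantifiers. Let $P$ be the type of an object over $\emptyset$.

Fix a model $M$, a parameter $e\notin M$, and an object $o$ which is not $E_e$-equivalent to any element of $M$. Let $\fp$ be the global type saying that $E_e(x,o)$ holds and that $x$ lies in a new class of every other relation. The formula $E_e(x,o)$ divides over $M$. However, the restriction of $\fp$ to $M\cup P(\FC)$ is contained in the invariant type of an object lying in a new class of every relation. So this restriction does not fork over $M$.
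\end{example}

Finally, we proved Proposition \ref{prop:delete} only for tame rows. This was enough for Theorem A because of Theorem \ref{thm:witness}. The corresponding statement for dp-rank in \cite{KOU} has no such restriction.

\begin{question}
Does Proposition \ref{prop:delete} hold for a tame tuple $a$ and arbitrary mutually indiscernible sequences?
\end{question}

\end{document}
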